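\documentclass[11pt]{article}
\usepackage[margin=2cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{question}[theorem]{Question}
\newtheorem*{defn*}{Definition}

\newcommand{\tp}{\mathrm{tp}}
\newcommand{\tc}{\mathrm{tc}}
\newcommand{\hp}{\mathrm{hp}}
\newcommand{\Gnp}{\mathcal{G}(n,p)}
\newcommand{\F}{\mathbb{F}_q}
\newcommand{\E}{\mathbb{E}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\eps}{\varepsilon}

\title{Partitioning complete and random graphs into monochromatic trees}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
How many vertex-disjoint monochromatic trees does it take to partition an $r$-edge-coloured complete graph? In 1991, strengthening a case of Ryser's conjecture, Erd\H{o}s, Gy\'arf\'as and Pyber conjectured that $r-1$ are enough. If the trees may overlap then $r$ trivially suffice, and Haxell and Kohayakawa proved that $r$ disjoint trees suffice when the number of vertices is very large. We show that the true answer is $\Theta(r\log r)$. More generally, for graphs of independence number $\alpha$ the answer is $\Theta(\alpha r\log r)$, which determines the order of magnitude in the partition version of Ryser's problem.

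The same phenomenon occurs in random graphs. Brada\v{c} and Buci\'c proved that $r^2$ monochromatic trees cover $\Gnp$ as soon as any bounded number do. We show that at this point a partition requires $\Theta(r^2\log r)$ trees. We also determine the exponent of the threshold for a partition into $r$ trees, up to a factor polynomial in $r$.
\end{abstract}

\section{Introduction}

Is it harder to partition an edge-coloured graph into monochromatic trees than to cover it with them? Let $\tc_r(G)$ be the least $t$ such that, however we colour the edges of $G$ with $r$ colours, some $t$ monochromatic trees cover $V(G)$. Define $\tp_r(G)$ in the same way, but require the trees to be vertex-disjoint. A single vertex counts as a tree. For the history of such problems we recommend the surveys \cite{survey,DKMS}.

The monochromatic stars centred at the vertices of a maximal independent set show that $\tc_r(G)\le r\alpha(G)$. Ryser's conjecture is equivalent to the stronger bound $\tc_r(G)\le (r-1)\alpha(G)$. In 1991, Erd\H{o}s, Gy\'arf\'as and Pyber \cite{EGP} conjectured that for complete graphs disjointness costs nothing, that is, $\tp_r(K_n)\le r-1$ for all $n$ and $r\ge2$. They proved this for $r=3$, and they proved the general bound $O(r^2\log r)$, even for partitions into cycles. Fujita, Furuya, Gy\'arf\'as and T\'oth \cite{FFGT} later extended the conjecture to $\tp_r(G)\le (r-1)\alpha(G)$ and confirmed it for $r=2$.

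The main evidence for these conjectures is a theorem of Haxell and Kohayakawa \cite{HK}, which says that $\tp_r(K_n)\le r$ when $n$ is large in terms of $r$. Bal and DeBiasio \cite{BD} showed that $n\ge 3r^2r!\log r$ is large enough. A recent preprint \cite{OAI} disproves Ryser's conjecture by constructing, for infinitely many $r$, complete graphs with $\tc_r(K_n)=r$. So $r-1$ has to be replaced by at least $r$, and in view of the Haxell--Kohayakawa theorem one might expect this to be the only correction needed. To our knowledge, no lower bound exceeding $r$ was known. Our main result shows that the conjecture is wrong by an unbounded factor.

\begin{theorem}\label{thm:lower}
For every sufficiently large $r$ there is an $n=\Theta(r^{7/6})$ such that $\tp_r(K_n)\ge \frac{1}{2000}\, r\log r$.
\end{theorem}

The closest earlier result is due to Li and Wang \cite{LW}, who showed that partitions into monochromatic \emph{paths} can require $(1-o(1))r\log\log r$ pieces. Their argument uses the fact that a path has an almost perfect matching, and their examples can be made arbitrarily large. Neither feature is available for trees. In particular, our graphs are necessarily covered by $r$ stars which overlap in just one vertex.

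Our second result shows that Theorem~\ref{thm:lower} is tight up to the constant, and that superlinear behaviour is only possible when $n$ is at most polynomial in $r$.

\begin{theorem}\label{thm:upper}
Let $r\ge 2$.
\begin{enumerate}[label=\alph*)]
\item Every graph $G$ satisfies $\tp_r(G)\le \alpha(G)\, r(\log r+13)$.
\item If $n\ge 10^5r^7$, then $\tp_r(K_n)\le 9r$.
\end{enumerate}
\end{theorem}

For comparison, S\'ark\"ozy's theorem on cycle partitions \cite{Sar} gives $\tp_r(G)\le 25(\alpha r)^2\log(\alpha r)$, where $\alpha=\alpha(G)$. Taking $\alpha$ disjoint copies of the graph from Theorem~\ref{thm:lower}, we conclude that
\[ \max\{\tp_r(G) : \alpha(G)=\alpha\}=\Theta(\alpha r\log r), \]
uniformly in $\alpha\ge1$ and $r\ge2$.

\subsection*{Partitioning random graphs}

The random analogue of the Erd\H{o}s--Gy\'arf\'as--Pyber problem was raised by Bal and DeBiasio \cite{BD}, and for two colours it was solved by Kohayakawa, Mota and Schacht \cite{KMS}. For more colours, most of the progress has concerned covers. Buci\'c, Kor\'andi and Sudakov \cite{BKS} proved that $\tc_r(\Gnp)$ becomes bounded at $p=(\log n/n)^{1/r}$ and that it has order $r^2$ there. Brada\v{c} and Buci\'c \cite{BB} sharpened the upper bound to $r^2$. Much less was known about partitions. Bal and DeBiasio found $r$ disjoint trees missing only $O(\log n/p)$ vertices, and a theorem of Lang and Lo \cite{LL} on cycles gives $\tp_r(\Gnp)=O(r^4\log r)$ for $p$ above roughly $n^{-1/(2r)}$. We determine the order of $\tp_r(\Gnp)$ where it first becomes bounded. It turns out that the theorem of Brada\v{c} and Buci\'c does not extend to partitions.

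\begin{theorem}\label{thm:start}
For every $r\ge2$ there are constants $C,c>0$ such that for $G\sim\Gnp$,
\begin{enumerate}[label=\alph*)]
\item if $p>C\left(\frac{\log n}{n}\right)^{1/r}$, then w.h.p.\ $\tp_r(G)\le 4r^2(\log r+13)$, and
\item if $p<c\left(\frac{\log n}{n}\right)^{1/(r+1)}$ and $r$ is sufficiently large, then w.h.p.\ $\tp_r(G)\ge \frac1{2000}(r-1)^2\log (r-1)$.
\end{enumerate}
\end{theorem}

Let us now turn to denser random graphs. Following \cite{BKS}, for $\ell>r$ let $\hp_r(\ell)$ be the largest cover number of an $r$-partite $r$-uniform hypergraph in which any $\ell$ edges have a cover with at most one vertex in each part. It is shown in \cite{BKS} that this parameter essentially determines $\tc_r(\Gnp)$ for $p\approx n^{-1/\ell}$. We prove that it also bounds the partition number, once $\ell$ is increased by a modest factor.

\begin{theorem}\label{thm:dense}
Let $\ell>r\ge2$ and $k=\lceil 10^6r^6\ell\log\ell\rceil$. There is a constant $C$ such that if $p>C\left(\frac{\log n}{n}\right)^{1/k}$, then w.h.p.\ $G\sim\Gnp$ satisfies $\tp_r(G)\le \hp_r(\ell)+r$. If $\ell\ge 2^r$, then w.h.p.\ $\tp_r(G)\le r$.
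\end{theorem}

Since $\hp_r(r+1)\le r^2$, the logarithm in Theorem~\ref{thm:start} has disappeared by the time $k$ reaches order $r^7\log r$. At the other end of the range, it is proved in \cite{BKS} that w.h.p.\ $\tc_r(\Gnp)>r$ for $p<(c\log n/n)^{\sqrt r/2^{r-2}}$. Hence the threshold for a partition into $r$ monochromatic trees, which Bal and DeBiasio originally asked about, is $n^{-1/k}$ with $k=2^{r+O(\log r)}$.

\medskip
\textbf{Notation.} Logarithms are natural unless a base is shown. In statements about $\Gnp$ the number of colours is fixed, and w.h.p.\ means with probability tending to $1$ as $n\to\infty$. An \emph{$r$-edge-coloured multigraph} $G$ consists of simple graphs $G_1,\dots,G_r$ on a common vertex set, where $G_i$ holds the edges of colour $i$.

\medskip
\textbf{Organisation of the paper.} Section~2 collects the known results we need. In Section~3 we give the construction behind Theorem~\ref{thm:lower}, and in Section~4 we prove Theorem~\ref{thm:upper}. Section~5 deals with random graphs and contains the proofs of Theorems~\ref{thm:start} and~\ref{thm:dense}.

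\section{Preliminaries}

We use Chernoff's bound in the following form: a sum $X$ of independent indicator variables satisfies $\Pr(X<\E X/2)\le e^{-\E X/8}$. A random subset is \emph{$\eta$-random} if it contains each element independently with probability $\eta$. Harris's inequality states that for such a subset, the probability that several decreasing events all occur is at least the product of their probabilities. Both results can be found in \cite{AS}.

The first lemma is the standard property of Paley tournaments, due to Graham and Spencer \cite{GS}.

\begin{lemma}\label{lem:paley}
Let $q\equiv3\pmod 4$ be a sufficiently large prime and let $Q\subseteq\F$ be the set of squares, including $0$. Then $Q\cup(-Q)=\F$, and any union of at most $\frac14\log_2q$ translates of $Q$ misses at least $q^{3/4}/2$ elements of $\F$.
\end{lemma}

\begin{proof}
The first claim holds because $-1$ is not a square. Let $\psi$ be the quadratic character and let $j_1,\dots,j_k\in\F$ be distinct. Weil's bound says that $|\sum_u\psi(g(u))|\le(\deg g-1)\sqrt q$ for every non-constant squarefree polynomial $g$. Expanding the product, we obtain $\sum_u\prod_{l}(1-\psi(u-j_l))\ge q-2^kk\sqrt q$. Each term is at most $2^k$, and it vanishes unless $u$ is one of the $j_l$ or lies outside $\bigcup_l(Q+j_l)$. So this union misses at least $q2^{-k}-k\sqrt q-k$ elements, which suffices.
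\end{proof}

\begin{lemma}[{\cite[Lemma 6.4]{BD}, see also \cite[Lemma 2.4]{BB}}]\label{lem:indep}
Given $k\ge2$ and $m$, there is $c>0$ such that the following holds w.h.p.\ for $p\le c(\log n/n)^{1/k}$. The graph $\Gnp$ has an independent set $I$ of size $m$ such that every vertex has fewer than $k$ neighbours in $I$.
\end{lemma}

Finally, we need a special case of Alon's set-pairs theorem.

\begin{theorem}[Alon \cite{Alon}]\label{thm:alon}
Suppose a ground set is split into $r$ parts, and each of the subsets $A_1,B_1,\dots,A_m,B_m$ has at most one element in every part. If $A_j\cap B_j=\emptyset$ for all $j$, and $A_j\cap B_{j'}\ne\emptyset$ for all $j<j'$, then $m\le2^r$.
\end{theorem}

\section{The construction}

Let us first explain the idea. Most colour classes will be disjoint unions of small bipartite graphs, which we call tiles. One side of a tile, its head, lies inside a set of only $q$ vertices called a column. A tree in a tile has to use up a vertex of the head, so a partition can use at most $q$ tiles per column. This rules out the cover by the stars at one vertex, which takes far more tiles from a single column.

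It remains to rule out all other efficient covers. The heads will be translates of $Q$, so covering a column by heads takes order $\log q$ of them. The other sides, the tails, will be random. A bilinear form ensures that the tails cannot be aimed at the vertices which the heads leave uncovered. The randomness comes from assigning a random injection to each vertex, a device which also appears in \cite{LW}.

\subsection*{The colouring}

Let $q$ and $Q$ be as in Lemma~\ref{lem:paley}. Fix a linear order on $\F$ and the bilinear form
\[ \langle h,h'\rangle=h_1h_2'-h_2h_1'+h_3h_4'-h_4h_3' \]
on $\F^4$, which is non-degenerate and antisymmetric. The vertex set is
\[ V=\{(a,s,h,u): a,s,u\in\F,\ h\in\F^4\}, \]
so $|V|=q^7$. The $q^6$ vertices with a given first coordinate $a$ form \emph{block} $a$. The $q$ vertices with given first three coordinates $w=(a,s,h)$ form \emph{column} $w$. For $h\in\F^4$ and a vertex $y=(b,s',h',v)$, put
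\[ j_h(y)=v-\langle h,h'\rangle. \]
Independently for each vertex $y$, choose a uniformly random injection $f_y\colon\F^4\to[2q^4]$.

A \emph{tile} is a quadruple $(w,b,j,c)$, where $w=(a,s,h)$ is a column, $b\in\F\setminus\{a\}$, $j\in\F$ and $c\in[2q^4]$. We associate with it
\begin{itemize}
\item the \emph{head} $\{(a,s,h,u):u\in Q+j\}$,
\item the \emph{tail} $\{y\text{ in block }b: j_h(y)=j \text{ and } f_y(h)=c\}$, and
\item the \emph{colour} $(a+b,\ \mathbf 1_{a<b},\ s+j,\ c)$.
\end{itemize}
The vertices of a tile are those in its head or tail. There are at most $2q^{12}$ tiles and they use at most $4q^6$ colours.

\begin{lemma}\label{lem:tiles}
The following hold for every choice of the injections.
\begin{enumerate}[label=\alph*)]
\item Given two vertices in different blocks, some tile has one of them in its head and the other in its tail.
\item Distinct tiles of the same colour are vertex-disjoint.
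\end{enumerate}
\end{lemma}

\begin{proof}
For a), let $x=(a,s,h,u)$ and $y=(b,s',h',v)$ with $a\neq b$. By antisymmetry,
\[ u-j_h(y)=u-v+\langle h,h'\rangle=-(v-j_{h'}(x)). \]
Since $Q\cup(-Q)=\F$, we may assume by symmetry that $u-j_h(y)\in Q$. The tile $((a,s,h),b,j_h(y),f_y(h))$ is then as required.

For b), we recover a tile $((a,s,h),b,j,c)$ from its colour and any one of its vertices $z$. The block of $z$ and the sum $a+b$ determine $\{a,b\}$, and $\mathbf 1_{a<b}$ says which of the two is $a$. In particular, we know whether $z$ is in the head or the tail. We also know $c$. If $z$ is in the head, then it determines $s$ and $h$, and we get $j$ from $s+j$. If $z$ is in the tail, then $h=f_z^{-1}(c)$ and $j=j_h(z)$, and we get $s$ from $s+j$.
\end{proof}

We now colour the complete graph on $V$. For each edge between different blocks, we pick one tile as in part a) and give the edge the colour of that tile. The edges inside each block are coloured properly, using the same $q^6$ new colours for all blocks. Altogether we use at most $5q^6$ colours.

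By part b), every monochromatic tree with at least three vertices lies in a single tile, and it contains a vertex of the head of that tile. Set
\[ t=\left\lfloor \tfrac1{64}q^6\log q\right\rfloor, \]
and call a set $\T$ of tiles \emph{admissible} if $|\T|\le t$ and each column is the first entry of at most $q$ tiles in $\T$. Note that this notion does not depend on the injections. Suppose $V$ is partitioned into at most $t$ monochromatic trees. The tiles containing the trees with at least three vertices form an admissible set, because the trees are disjoint and a column has $q$ vertices. These tiles cover all but at most $2t$ vertices. We will show that, for most choices of the injections, no admissible set does this.

\subsection*{Admissible sets leave many vertices uncovered}

\begin{lemma}\label{lem:uncovered}
Let $q$ be sufficiently large and fix an admissible set $\T$. With probability at least $1-\exp(-q^{13/2}/40)$, at least $q^{13/2}/10$ vertices lie in no tile of $\T$.
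\end{lemma}

\begin{proof}
We start with the heads, which are not random. Call a column \emph{light} if it is the first entry of at most $\frac14\log_2q$ tiles in $\T$. Let $t_b$ be the number of tiles in $\T$ with second entry $b$, and call block $b$ \emph{light} if $t_b\le 4t/q$. At most $4t/\log_2q\le q^6/4$ columns and at most $q/4$ blocks are not light. So at least $q^6/2$ light columns lie in light blocks. By Lemma~\ref{lem:paley}, the light blocks therefore contain at least $q^{27/4}/4$ vertices which lie in no head of a tile in $\T$.

Next we show that few vertices are candidates for many tails. For $y$ in block $b$ and $h\in\F^4$, let $L_h(y)$ be the number of tiles in $\T$ of the form $((a,s,h),b,j_h(y),c)$, where $a,s,c$ are arbitrary. Put $L(y)=\sum_hL_h(y)$. These numbers do not depend on the injections. Only $q^2$ columns have a given $h$, so admissibility gives
\begin{equation}\label{eq:cap}
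L_h(y)\le q^3.
\end{equation}
Let $y=(b,s',h',v)$ be a uniformly random vertex of a light block $b$. For $h\ne\tilde h$, the difference $j_h(y)-j_{\tilde h}(y)=\langle\tilde h-h,h'\rangle$ is uniform in $\F$, and $v$ is uniform and independent of $h'$. Hence the variables $j_h(y)$ are uniform and pairwise independent. For fixed $b$, the number $L_h(y)$ is a function of $j_h(y)$, so the $L_h(y)$ are pairwise independent too. Writing $\mu=\frac1{16}q^4\log q$ and using \eqref{eq:cap}, we get
\[ \E L(y)=t_b/q\le\mu \qquad\text{and}\qquad \operatorname{Var}L(y)\le\sum_h\E L_h(y)^2\le q^3\mu. \]
By Chebyshev's inequality, $L(y)>2\mu$ holds for at most a $q^3/\mu=16/(q\log q)$ proportion of the block. This accounts for $O(q^6)$ vertices over all light blocks. Consequently, there is a set $U$ of at least $q^{27/4}/5$ vertices $y$ which lie in no head of a tile in $\T$ and satisfy $L(y)\le2\mu$.

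Finally, we expose the injections. A vertex $y\in U$ lies in no tail of a tile in $\T$ provided that, for each $h$, the value $f_y(h)$ avoids a prescribed set of size at most $L_h(y)$. Reveal these values one at a time. Given the earlier ones, $f_y(h)$ is uniform on a set of size at least $q^4$. By \eqref{eq:cap} and the inequality $1-x\ge e^{-2x}$ for $0\le x\le1/2$, the probability that $y$ is uncovered is at least
\[ \prod_h\left(1-\frac{L_h(y)}{q^4}\right)\ge\exp\left(-\frac{2L(y)}{q^4}\right)\ge\exp\left(-\frac{4\mu}{q^4}\right)=q^{-1/4}. \]
This event depends only on $f_y$. So the number of uncovered vertices in $U$ is a sum of independent indicators with mean at least $q^{13/2}/5$, and Chernoff's bound completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
There are at most $(2q^{12}+1)^t=\exp(O(q^6\log^2q))$ admissible sets. By Lemma~\ref{lem:uncovered} and a union bound, for large $q$ we can choose the injections so that every admissible set misses at least $q^{13/2}/10>2t$ vertices. The resulting colouring has no partition into at most $t$ monochromatic trees.

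Given a large $r$, take the largest prime $q\equiv3\pmod4$ with $5q^6\le r$. By the prime number theorem for arithmetic progressions, $q^6=(1-o(1))r/5$. Hence $n=q^7=\Theta(r^{7/6})$ and $t=(1-o(1))\,r\log r/1920$.
\end{proof}

\section{Upper bounds}

It is convenient to separate the vertices which hold a tree together from those which are only attached as leaves.

\begin{defn*}
Let $G$ be an $r$-edge-coloured multigraph. A \emph{core} of colour $i$ is a non-empty set of vertices which induces a connected subgraph of $G_i$. It \emph{dominates} a vertex $v$ if it contains $v$ or a $G_i$-neighbour of $v$. A \emph{frame} is a family of pairwise disjoint cores such that every vertex is dominated by one of them.
\end{defn*}

A frame with $t$ cores gives a partition into $t$ monochromatic trees, since each vertex outside the cores can be added to a core which dominates it.

To obtain disjoint cores, we let each vertex decide in advance which colour it will serve. A \emph{random labelling} $\lambda$ independently gives each vertex the label $i$ with probability $\rho=1/(2r)$, for each $i\in[r]$, and leaves it unlabelled with probability $1/2$. Write $F_i=G_i[\lambda^{-1}(i)]$. We call the components of the graphs $F_i$ \emph{pieces}, and we regard a component of $F_i$ as a core of colour $i$. Distinct pieces are disjoint.

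For a vertex $x$, let $\K(x)$ be the set of pieces which dominate $x$. Let $Z(x)$ be the set of vertices in the closed neighbourhood of $x$ which are not dominated by any member of $\K(x)$. The next lemma says that for a typical $x$, the pieces in $\K(x)$ are a good substitute for the stars at $x$. It is similar in spirit to the edge-sampling lemma of Karger, Klein and Tarjan \cite{KKT}.

\begin{lemma}\label{lem:root}
Let $G$ be an $r$-edge-coloured multigraph on a non-empty vertex set $V$. With probability at least $1/2$ over a random labelling, some vertex $x$ satisfies $|\K(x)|\le8r$ and $|Z(x)|\le20r^2$.
\end{lemma}

\begin{proof}
Fix a colour $i$. Let $d_i(x)$ be the number of components of $F_i-x$ which contain a $G_i$-neighbour of $x$. It does not depend on the label of $x$. If $x\in V(F_i)$, then $d_i(x)$ is at most the degree of $x$ in any maximal spanning forest of $F_i$. Hence
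\[ \rho\sum_{x\in V}\E d_i(x)=\E\sum_{x\in V(F_i)}d_i(x)\le2\,\E|V(F_i)|=2\rho|V|. \]
The number of pieces of colour $i$ which dominate $x$ is $1$ if $\lambda(x)=i$, and $d_i(x)$ otherwise. Its expectation is $\rho+(1-\rho)\E d_i(x)$, which is at most $2$ on average over $x$. Therefore $\E\sum_x|\K(x)|\le2r|V|$.

Now suppose that $z\in Z(x)$ and $xz\in E(G_i)$. Then $xz$ is a bridge of $G_i[\lambda^{-1}(i)\cup\{x,z\}]$, as the interior of any other $x$--$z$ path in this graph would lie in a piece dominating both $x$ and $z$. The event that $xz$ is such a bridge does not depend on the labels of $x$ and $z$, and if both labels equal $i$ then it says that $xz$ is a bridge of $F_i$. Since $F_i$ has at most $|V(F_i)|$ bridges, the expected number of ordered pairs $(x,z)$ for which the event occurs is at most $2\rho|V|/\rho^2=4r|V|$. Summing over the colours and allowing for $z=x$ gives $\E\sum_x|Z(x)|\le5r^2|V|$.

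Choose $x$ uniformly at random. By Markov's inequality, each of the two required bounds fails with probability at most $1/4$.
\end{proof}

The following proposition implies Theorem~\ref{thm:upper}~a). The extra information about the cores will be needed for random graphs.

\begin{proposition}\label{prop:alpha}
Let $G$ be an $r$-edge-coloured multigraph with independence number at most $\alpha$, and take $\alpha$ independent random labellings. With probability at least $2^{-\alpha}$, there is a frame with at most $\alpha r(\log r+13)$ cores in which at most $20r^2\alpha$ core vertices are unlabelled in all the labellings.
\end{proposition}

\begin{proof}
Put $S_1=V(G)$. In round $j$, if $S_j\neq\emptyset$, we apply Lemma~\ref{lem:root} to $G[S_j]$ with the $j$th labelling. The set $S_j$ is determined by the earlier labellings, so with conditional probability at least $1/2$ we find a vertex $x_j$ as in the lemma. We take the members of $\K(x_j)$ as cores. To form $S_{j+1}$, we remove from $S_j$ the set $Z(x_j)$ and all vertices dominated by these cores. This removes $x_j$ and all its neighbours, so $S_{\alpha+1}=\emptyset$, or else we would find an independent set of size $\alpha+1$.

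With probability at least $2^{-\alpha}$ all rounds succeed. We then have at most $8r\alpha$ disjoint cores made of labelled vertices. They dominate every vertex outside $L=\bigcup_jZ(x_j)$, and they are disjoint from $L$. Moreover, $|L|\le20r^2\alpha$.

We partition $L$ greedily. In any set of $m$ vertices, the stars centred at a maximal independent set include a monochromatic one with at least $m/(r\alpha)$ vertices. After removing $\lceil r\alpha\log(20r)\rceil$ such stars from $L$, at most $r\alpha$ vertices remain, and we take these as singletons. The total number of cores is at most $8r\alpha+r\alpha\log(20r)+1+r\alpha\le\alpha r(\log r+13)$.
\end{proof}

When $n$ is large, the greedy step can be replaced by a cheaper one.

\begin{proof}[Proof of Theorem~\ref{thm:upper}~b)]
By Lemma~\ref{lem:root} and Chernoff's bound, there is a labelling with at least $n/4$ unlabelled vertices and a vertex $x$ with $|\K(x)|\le8r$ and $|Z(x)|\le20r^2$. The pieces in $\K(x)$ dominate every vertex outside $L=Z(x)$. Let $U$ be the set of unlabelled vertices outside $L$. Call $y\in U$ \emph{bad} if, for some colour $i$ and distinct $u,v\in L$, it is one of fewer than $|L|$ common neighbours of $u$ and $v$ in $U$ in colour $i$. At most $r|L|^3\le8000r^7<|U|$ vertices are bad, so some $y\in U$ is not.

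Split $L$ into $r$ classes according to the colour of the edge to $y$. Any two vertices of class $i$ have at least $|L|$ common neighbours in $U$ in colour $i$. We can therefore greedily join up each class into a monochromatic path, using distinct vertices of $U$. These paths avoid the pieces in $\K(x)$, and together with them they form a frame with at most $9r$ cores.
\end{proof}

\section{Random graphs}

We begin with the lower bound, for which we hide many copies of our construction in an independent set.

\begin{proof}[Proof of Theorem~\ref{thm:start}~b)]
Let $F$ be a complete graph with colours from $[r-1]$ as given by Theorem~\ref{thm:lower}, and let $F'$ be the disjoint union of $r-1$ copies of $F$. By Lemma~\ref{lem:indep}, w.h.p.\ $G$ has an independent set $I$ of size $|V(F')|$ in which every vertex of $G$ has at most $r$ neighbours. Identify $I$ with $V(F')$.

Give colour $r$ to all edges of $G$ outside $I$. If $y\notin I$ has fewer than $r$ neighbours in $I$, give its edges to $I$ distinct colours from $[r-1]$. Otherwise two of its neighbours $x,x'$ lie in the same copy of $F$. We then give $yx$ and $yx'$ the colour which $xx'$ has in $F'$, and we give the remaining $r-2$ edges from $y$ to $I$ the other $r-2$ colours of $[r-1]$, one each.

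No edge of colour $r$ meets $I$. A path of length two in colour $i<r$ between vertices of $I$ corresponds to an edge of colour $i$ in $F'$. So each monochromatic tree of $G$ which meets $I$ does so in a set that is connected in one colour of $F'$. A partition of $G$ into $t$ monochromatic trees thus yields a partition of $F'$ into at most $t$ such trees, which forces $t\ge\frac1{2000}(r-1)^2\log(r-1)$.
\end{proof}

\subsection*{The robust closure}

For covers, one may join any two vertices which are connected by a monochromatic path. For partitions, we can only afford to do so if the connection survives the loss of most vertices to other trees.

\begin{defn*}
Let $G$ be an $r$-edge-coloured graph on $n$ vertices and let $0<\eta<1$. The \emph{robust closure} $G^\eta$ is the following $r$-edge-coloured multigraph on $V(G)$. Distinct vertices $u,v$ are joined in colour $i$ if, with probability at least $1-n^{-3}$, an $\eta$-random subset of $V(G)$ contains the interior of some $u$--$v$ path of colour $i$ in $G$.
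\end{defn*}

\begin{lemma}\label{lem:transfer}
Fix positive integers $r,\alpha,D$, put $\eta=2^{-\alpha}/(r(D+1))$, and let $G$ be an $r$-edge-coloured graph on sufficiently many vertices. Take $\alpha$ independent random labellings. Suppose that, with probability at least $2^{-\alpha}$, the closure $G^\eta$ has a frame with at most $t$ cores in which at most $D$ core vertices are unlabelled in all the labellings. Then $G$ can be partitioned into at most $t$ monochromatic trees.
\end{lemma}

\begin{proof}
To each vertex which is unlabelled in all the labellings, assign an independent uniformly random tag from $[D+1]\times[r]$. The set $R_{d,i}$ of vertices with tag $(d,i)$ is $\eta$-random. So with probability $1-O(1/n)$, for all $d$ and $i$, the ends of each edge of colour $i$ in $G^\eta$ are joined in $G$ by a path of colour $i$ with interior in $R_{d,i}$. Fix an outcome for which this holds and the frame exists.

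At most $D$ core vertices have a tag, so for some $d$ the sets $R_{d,1},\dots,R_{d,r}$ avoid all the cores. Let $W_i$ be the union of the cores of colour $i$. The sets $W_i\cup R_{d,i}$ are pairwise disjoint. As new cores, take the components of $G_i[W_i\cup R_{d,i}]$ which meet $W_i$, for all $i\in[r]$. Each old core lies in a single new one, which dominates in $G$ everything that the old core dominated in $G^\eta$. Hence $G$ has a frame with at most $t$ cores.
\end{proof}

To apply Proposition~\ref{prop:alpha} we need to bound the independence number of $G^\eta$. The first half of the next proof is the bootstrapping argument from \cite[Section 3]{BKS}, which builds on \cite{KMNSS}. We repeat it because we need a polynomially small failure probability.

\begin{lemma}\label{lem:closure}
For all $r\ge2$ and $0<\eta<1$ there is a constant $C$ such that if $p>C(\log n/n)^{1/r}$, then w.h.p.\ every $r$-edge-colouring of $G\sim\Gnp$ satisfies $\alpha(G^\eta)\le4r-3$.
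\end{lemma}

\begin{proof}
Let $M=r\binom{4r-2}{2}$ and $K=3M+4r$. Fix disjoint vertex sets $S$ and $R$ with $|S|=4r-2$ and $|R|\ge\eta n/2$. Say that $S$ is \emph{linked through} $R$ if, in every $r$-edge-colouring of $G$, two vertices of $S$ lie in the same monochromatic component of $G[S\cup R]$. We first show that this fails with probability at most $n^{-K}$. Consider the following properties.
\begin{enumerate}[label=P\arabic*)]
\item For every $B\subseteq S$ of size $r-1$ and every $A\subseteq(S\cup R)\setminus B$ with $1\le|A|\le1/p$, at least $20r|A|\log n$ vertices of $R\setminus A$ are adjacent to all of $B$ and to some vertex of $A$.
\item Any two disjoint sets of size at least $10\log n/p$ are joined by an edge.
\end{enumerate}
For given $A$ and $B$, the count in P1) is binomial with mean at least $\frac{\eta n}4\cdot p^{r-1}\cdot\frac{p|A|}2\ge\frac{\eta C^r}8|A|\log n$. For large $C$, Chernoff's bound shows that it is too small with probability at most $n^{-(K+2)|A|}$. So P1) fails with probability $O(n^{-K-1})$. With $s=\lceil10\log n/p\rceil$, property P2) fails with probability at most $n^{2s}e^{-ps^2}\le n^{-8s}=o(n^{-K})$.

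Assume both properties, and suppose that in some colouring no monochromatic component of $G[S\cup R]$ contains two vertices of $S$. Fix $X\subseteq S$ of size $2r-1$. Call a vertex of $R$ \emph{attached} to an $r$-set $X'\subseteq X$ if each of its $r$ monochromatic components in $G[S\cup R]$ meets $X'$. A common neighbour of $X'$ in $R$, which exists by P1), sends distinct colours to $X'$ and so is attached to $X'$.

Let $A$ be a set of vertices attached to $X'$, with $1\le|A|\le1/p$, and apply P1) with $B=X\setminus X'$. Each vertex $u$ that we obtain has an edge to $A$, of colour $i$ say, so its component in colour $i$ contains some $w\in X'$. Its $r-1$ edges to $B$ must then have distinct colours other than $i$, so $u$ is attached to $B\cup\{w\}$. There are $r$ choices for $w$, so at least $20|A|\log n$ vertices are attached to one and the same $r$-set. Iterating, we reach a set of size $\lfloor1/p\rfloor\ge1/(2p)$, and one more step gives $10\log n/p$ vertices attached to an $r$-subset of $X$. The same argument gives as many vertices attached to an $r$-subset of $S\setminus X$. These two sets either intersect or, by P2), are joined by an edge. In both cases some monochromatic component meets both $X$ and $S\setminus X$, a contradiction.

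Now let $R$ be an $\eta$-random subset of $V(G)$, independent of $G$. For each $S$, the probability over both $G$ and $R$ that $S$ is not linked through $R\setminus S$ is at most $2n^{-K}$. By Markov's inequality and a union bound over $S$, w.h.p.\ $G$ is such that
\begin{equation}\label{eq:linked}
\Pr\nolimits_R(S\text{ is not linked through }R\setminus S)\le n^{-3M}\quad\text{for every $S$ of size $4r-2$.}
\end{equation}
Suppose that for some colouring, a set $S$ of size $4r-2$ is independent in $G^\eta$. For each pair $u,v\in S$ and each colour $i$, consider the event that no $u$--$v$ path of colour $i$ has its interior in $R$. These $M$ events are decreasing, and each has probability greater than $n^{-3}$. By Harris's inequality they all occur with probability greater than $n^{-3M}$. When they do, $S$ is not linked through $R\setminus S$, since a shortest monochromatic path in $G[S\cup R]$ between two vertices of $S$ would have its interior in $R$. This contradicts \eqref{eq:linked}.
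\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:start}~a)]
Set $\alpha=4r-3$ and $D=20r^2\alpha$, and let $\eta$ be as in Lemma~\ref{lem:transfer}. By Lemma~\ref{lem:closure}, w.h.p.\ Proposition~\ref{prop:alpha} applies to $G^\eta$ for every colouring of $G$. Lemma~\ref{lem:transfer} then gives a partition into at most $\alpha r(\log r+13)$ monochromatic trees.
\end{proof}

\subsection*{The connection to hypergraph covering}

The arguments for covers in \cite{BKS,BB} rely on the fact that a vertex lies in just one component of each colour. In contrast, a vertex may be dominated by many pieces of the same colour. We will show that, apart from boundedly many exceptions, each vertex has only one piece of each colour that matters.

\begin{proposition}\label{prop:local}
Let $r,\ell,k$ be as in Theorem~\ref{thm:dense}. Let $G$ be an $r$-edge-coloured multigraph in which every set of at most $k$ vertices can be split into $r$ possibly empty sets, the $i$th of which is a clique in $G_i$. With probability at least $1/2$ over a random labelling, $G$ has a frame with at most $8r^3$ unlabelled core vertices and at most $\hp_r(\ell)+r$ cores. If $\ell\ge2^r$, then $r$ cores suffice.
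\end{proposition}

\begin{proof}
Put $m=8r^2$ and $\eps=1/(512r^3\ell)$. A \emph{type} is a tuple $X=(X_1,\dots,X_r)$ of disjoint vertex sets, where $X_i$ is a clique in $G_i$ of size at most $m$. We say that $X$ \emph{reaches $v$ in colour $i$} if $|X_i|=m$, $v\notin X_i$, and $v$ is adjacent in $G_i$ to all of $X_i$. We say that $X$ \emph{reaches} $v$ if it does so in some colour or if $v\in\bigcup_iX_i$.

\medskip
\emph{Step 1: there is a probability distribution $\nu$ on types which reaches each vertex with probability at least $1-\eps$.} By the minimax theorem, it suffices to show that for every probability distribution $\pi$ on $V(G)$, some type reaches a set of $\pi$-measure at least $1-\eps$. We use the sample compression argument of Littlestone and Warmuth \cite{LiWa}.

Sample $v_1,\dots,v_k$ independently from $\pi$. Split the set of sampled vertices into cliques as in the hypothesis, and shrink each clique with more than $m$ vertices to size $m$. This gives a type which reaches every $v_j$. It is described by at most $rm$ pairs $(j,i)$, each recording that $v_j\in X_i$, and there are at most $(rk+1)^{rm}$ possible descriptions. Fix one of them and condition on the samples it mentions. If it describes a type which reaches measure less than $1-\eps$, then this type reaches all the remaining samples with probability at most $e^{-\eps(k-rm)}$. Since $rk+1\le\ell^{23}$ and $k-rm\ge k/2$, we have
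\[ (rk+1)^{rm}e^{-\eps(k-rm)}\le\exp\left(184r^3\log\ell-976r^3\log\ell\right)<1. \]
So for some outcome, the type we constructed reaches measure at least $1-\eps$.

\medskip
\emph{Step 2: choosing the labelling.} If $|X_i|=m$, let $Y_i(X)$ be the set of vertices of $X_i$ with label $i$. Call $X$ \emph{good} if all these sets are non-empty. A given type fails to be good with probability at most $r(1-\rho)^m\le re^{-4r}\le1/16$. So with probability at least $3/4$, the good types have $\nu$-measure at least $3/4$. Each non-empty $Y_i(X)$ is a clique in $F_i$ and therefore lies in a single piece. Let $\K(X)$ be the set of these pieces.

Fix a vertex $v$ and a colour $i$. The \emph{weight} of a component $J$ of $F_i-v$ is the $\nu$-measure of the types $X$ which reach $v$ in colour $i$ and satisfy $\emptyset\ne Y_i(X)\subseteq J$. Let $\sigma_i(v)$ be the total weight of all components except a heaviest one. It does not depend on the label of $v$. We claim that
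\begin{equation}\label{eq:sigma}
\sum_{v\in V(F_i)}\sigma_i(v)\le1.
\end{equation}
To see this, choose a root in each component of $F_i$. For $v\in V(F_i)$, at most one component of $F_i-v$ with positive weight contains a root. So $\sigma_i(v)$ is at most the measure of the types $X$ such that $X$ reaches $v$ in colour $i$, the set $Y_i(X)$ is non-empty, and every path in $F_i$ from a root to $Y_i(X)$ contains $v$. It suffices to show that each $X$ is counted for at most one $v$. If it were counted for $v$ and $v'$, then both would lie on one path from a root to $Y_i(X)$, with $v$ first, say. Following this path to $v$ and then stepping directly into $Y_i(X)$ would avoid $v'$, a contradiction.

By \eqref{eq:sigma} and independence, $\E\sum_{v\in V(G)}\sigma_i(v)\le1/\rho=2r$. Hence $\sum_{v,i}\sigma_i(v)\le8r^2$ with probability at least $3/4$. From now on we fix a labelling for which this holds and the good types have measure at least $3/4$. Such labellings have total probability at least $1/2$.

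\medskip
\emph{Step 3: the hypergraph.} Let $d(v)=\sum_i\sigma_i(v)+\nu(\{X:v\in\bigcup_iX_i\})$, so that $\sum_vd(v)\le8r^2+rm\le16r^3$. The set $W$ of vertices with $d(v)>1/(8\ell)$ has size at most $128r^3\ell=1/(4\eps)$.

For $v\notin W$, define a set $e(v)$ of pieces as follows. For each $i$ such that $F_i-v$ has a component of positive weight, include the piece containing a heaviest component. Each piece in $e(v)$ dominates $v$. If a good type $X$ reaches $v$ in colour $i$ and $Y_i(X)$ lies in the chosen heaviest component, then $\K(X)$ meets $e(v)$. So the good types with $\K(X)\cap e(v)=\emptyset$ have measure at most $\eps+d(v)\le1/(4\ell)$. As $\frac14+\eps|W|+\ell\cdot\frac1{4\ell}<1$, we obtain the following.
\begin{itemize}
\item[$(*)$] For any set of at most $\ell$ vertices outside $W$, there is a good type $X$ which reaches all of $W$ and for which $\K(X)$ meets $e(v)$ for every $v$ in the set.
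\end{itemize}

Consider the hypergraph whose vertices are the pieces, split into $r$ parts by colour, and whose edges are the sets $e(v)$. By $(*)$, its edges are non-empty and any $\ell$ of them have a cover with at most one vertex in each part. Padding the edges with new vertices of degree one makes it $r$-uniform without changing the cover number. So some family $\K$ of at most $\hp_r(\ell)$ pieces meets every $e(v)$, and hence dominates $V(G)\setminus W$.

Take any type $X$ given by $(*)$. As cores we use the pieces in $\K\cup\K(X)$ and, for each $i$ with $|X_i|<m$, the part of the clique $X_i$ outside these pieces, if it is non-empty. Since $X$ is good and reaches all of $W$, these cores dominate $W$ as well. We have found a frame with at most $\hp_r(\ell)+r$ cores and at most $rm=8r^3$ unlabelled core vertices.

Finally, let $\ell\ge2^r$. It is enough to find a good type $X$ reaching all of $W$ such that $\K(X)$ meets every $e(v)$, since we may then take $\K=\K(X)$. Suppose there is none. For $j=1,\dots,2^r+1$, let $X^j$ be given by $(*)$ for $\{v_1,\dots,v_{j-1}\}$, and pick $v_j\notin W$ with $e(v_j)\cap\K(X^j)=\emptyset$. The sets $A_j=e(v_j)$ and $B_j=\K(X^j)$ contradict Theorem~\ref{thm:alon}.
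\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:dense}]
Let $\eta$ be as in Lemma~\ref{lem:transfer} with $\alpha=1$ and $D=8r^3$. For large $C$, Chernoff's bound and a union bound show that w.h.p.\ any $k$ vertices of $G$ have at least $3r^k\eta^{-1}\log n$ common neighbours. Consider any $r$-edge-colouring and any set $T$ of $k$ vertices. At least $3\eta^{-1}\log n$ of the common neighbours of $T$ send the same pattern of colours to $T$. Split $T$ into $r$ classes according to this pattern. An $\eta$-random set misses all of these common neighbours with probability at most $n^{-3}$, so the $i$th class is a clique of colour $i$ in $G^\eta$. Thus Proposition~\ref{prop:local} applies to $G^\eta$, and Lemma~\ref{lem:transfer} completes the proof.
\end{proof}

\section{Concluding remarks and open problems}

We have shown that $\max_n\tp_r(K_n)=\Theta(r\log r)$, although $\tc_r(K_n)\le r$ for all $n$. The table below summarises how the partition number depends on $n$. Its last column is from \cite{HK,BD}.

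\begin{center}
\begin{tabular}{c|c|c|c|c}
$n$ & any & some $n=\Theta(r^{7/6})$ & $\ge10^5r^7$ & $\ge3r^2r!\log r$\\
\hline
$\tp_r(K_n)$ & $\le r(\log r+13)$ & $\Omega(r\log r)$ & $\le9r$ & $\le r$
\end{tabular}
\end{center}

We have not tried to optimise the constants, and our construction says nothing about small $r$. It would be interesting to find the least $r$ for which $\tp_r(K_n)>r$ is possible. Theorem~\ref{thm:lower} also shows that some lower bound on $n$ is really needed in the Haxell--Kohayakawa theorem, but it leaves a wide gap.

\begin{question}
Is there an absolute constant $A$ such that $\tp_r(K_n)\le r$ whenever $n\ge r^A$?
\end{question}

For random graphs with $p\approx n^{-1/k}$, the partition number has order $r^2\log r$ when $r<k<r+1$, and it is $O(r^2)$ once $k$ reaches order $r^7\log r$. We do not know where in between the logarithm disappears. Nor do we know whether the polynomial loss in Theorem~\ref{thm:dense} is needed when $\ell=2^r$.

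\begin{question}
Do the properties $\tp_r(\Gnp)\le r$ and $\tc_r(\Gnp)\le r$ have the same threshold?
\end{question}

The answer is yes for $r=2$ by \cite{KMS}. For $r=3$, the question is whether the threshold $(\log n/n)^{1/4}$ found in \cite{BB} is also the threshold for partitions.

\begin{thebibliography}{99}

\bibitem{Alon} N.~Alon, \emph{An extremal problem for sets with applications to graph theory}, J. Combin. Theory Ser. A \textbf{40} (1985), 82--89.

\bibitem{AS} N.~Alon and J.~H. Spencer, \emph{The probabilistic method}, 4th ed., Wiley, 2016.

\bibitem{BD} D.~Bal and L.~DeBiasio, \emph{Partitioning random graphs into monochromatic components}, Electron. J. Combin. \textbf{24} (2017), P1.18.

\bibitem{BB} D.~Brada\v{c} and M.~Buci\'c, \emph{Covering random graphs with monochromatic trees}, arXiv:2109.02569.

\bibitem{BKS} M.~Buci\'c, D.~Kor\'andi, and B.~Sudakov, \emph{Covering graphs by monochromatic trees and Helly-type results for hypergraphs}, Combinatorica \textbf{41} (2021), 319--352.

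\bibitem{DKMS} L.~DeBiasio, Y.~Kamel, G.~McCourt, and H.~Sheats, \emph{Generalizations and strengthenings of Ryser's conjecture}, Electron. J. Combin. \textbf{28} (2021), P4.37.

\bibitem{EGP} P.~Erd\H{o}s, A.~Gy\'arf\'as, and L.~Pyber, \emph{Vertex coverings by monochromatic cycles and trees}, J. Combin. Theory Ser. B \textbf{51} (1991), 90--95.

\bibitem{FFGT} S.~Fujita, M.~Furuya, A.~Gy\'arf\'as, and \'A.~T\'oth, \emph{Partition of graphs and hypergraphs into monochromatic connected parts}, Electron. J. Combin. \textbf{19} (2012), no.~3, P27.

\bibitem{GS} R.~L. Graham and J.~H. Spencer, \emph{A constructive solution to a tournament problem}, Canad. Math. Bull. \textbf{14} (1971), 45--48.

\bibitem{survey} A.~Gy\'arf\'as, \emph{Vertex covers by monochromatic pieces -- a survey of results and problems}, Discrete Math. \textbf{339} (2016), 1970--1977.

\bibitem{HK} P.~E. Haxell and Y.~Kohayakawa, \emph{Partitioning by monochromatic trees}, J. Combin. Theory Ser. B \textbf{68} (1996), 218--222.

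\bibitem{KKT} D.~R. Karger, P.~N. Klein, and R.~E. Tarjan, \emph{A randomized linear-time algorithm to find minimum spanning trees}, J. ACM \textbf{42} (1995), 321--328.

\bibitem{KMS} Y.~Kohayakawa, G.~O. Mota, and M.~Schacht, \emph{Monochromatic trees in random graphs}, Math. Proc. Cambridge Philos. Soc. \textbf{166} (2019), 191--208.

\bibitem{KMNSS} D.~Kor\'andi, F.~Mousset, R.~Nenadov, N.~\v{S}kori\'c, and B.~Sudakov, \emph{Monochromatic cycle covers in random graphs}, Random Structures Algorithms \textbf{53} (2018), 667--691.

\bibitem{LL} R.~Lang and A.~Lo, \emph{Monochromatic cycle partitions in random graphs}, Combin. Probab. Comput. \textbf{30} (2021), 136--152.

\bibitem{LW} H.~Li and L.~Wang, \emph{Superlinear lower bounds for monochromatic path partitions}, arXiv:2608.09895.

\bibitem{LiWa} N.~Littlestone and M.~K. Warmuth, \emph{Relating data compression and learnability}, manuscript, 1986.

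\bibitem{OAI} OpenAI, \emph{A counterexample to Ryser's covering conjecture}, preprint, 2026, \url{https://github.com/openai/math}.

\bibitem{Sar} G.~N. S\'ark\"ozy, \emph{Monochromatic cycle partitions of edge-colored graphs}, J. Graph Theory \textbf{66} (2011), 57--64.

\end{thebibliography}

\end{document}
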